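\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Planar Birkhoff Sections for Flows with Non-orientable Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37D20, 57K30, 30F30}
\keywords{pseudo-Anosov flows, Birkhoff sections, almost equivalence, quadratic differentials}

\begin{abstract}
We show that a transitive pseudo-Anosov flow on a closed oriented $3$-manifold has a Birkhoff section of genus zero if and only if its invariant foliations are non-orientable. The proof classifies the flows with non-orientable foliations up to almost equivalence: the only invariant is the number of closed orbits with $d$ stable half-leaves, for each $d\geq 3$. In particular, the Anosov flows among them form a single class and have Birkhoff sections of every genus. For these flows, this settles a question of Fried and a problem of Christy and Ghys.
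\end{abstract}
\maketitle

\section{Introduction}

Birkhoff sections are to flows on $3$-manifolds what open books are to contact structures: they reduce a three-dimensional object to a map of a surface. Fried \cite{F2} proved that every transitive Anosov flow has one, and asked whether it can always be chosen of genus one. Two flows are \emph{almost equivalent} if they become orbit equivalent when finitely many closed orbits are removed from each. Christy and Ghys posed the related problem of classifying Anosov flows up to almost equivalence; see \cite[Problem 3.54]{Ki} and \cite{DS}.

Work on these problems has concentrated on orientable foliations. In that setting, Minakawa showed that all suspension flows are almost equivalent \cite{DS}. Genus one sections have been found for many geodesic flows \cite{D}, for flows with a return map of Penner type \cite{T2}, and for flows on graph manifolds \cite{T3}. A version of the classification which allows an additional move is proved in \cite{BST}. Fried's question, however, makes no orientability assumption \cite[Section 1.4]{T2}. For non-orientable foliations, the closest earlier result that we know is Tsang's theorem that horizontal Goodman surgery preserves almost equivalence \cite{T1}. We use it to solve both problems in the non-orientable case.

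Throughout, flows are defined on closed, connected, oriented $3$-manifolds, and Anosov flows count as pseudo-Anosov. A flow is \emph{non-orientable} if its stable line bundle, defined away from the singular orbits, is non-orientable. Let $d(\gamma)$ be the number of stable half-leaves of a closed orbit $\gamma$. The \emph{type} of a flow is the unordered finite list of those $d(\gamma)$ which are at least $3$.

\begin{theorem}\label{class}
Two non-orientable transitive pseudo-Anosov flows are almost equivalent if and only if they have the same type. In particular, any two non-orientable transitive Anosov flows are almost equivalent.
\end{theorem}

This tells us exactly which flows have a planar section.

\begin{theorem}\label{planar}
A transitive pseudo-Anosov flow has a Birkhoff section of genus zero if and only if it is non-orientable. In that case it has a Birkhoff section of every genus $g\geq 0$.
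\end{theorem}

Our plan resembles that of Onaran's proof that null-homologous loose knots lie on planar pages \cite{On}. She cuts a braid into generators and absorbs each of them by blow-ups. These add binding components and Dehn twists, whose sign can be controlled, but no genus. She then corrects the classical invariants by local moves and appeals to a flexibility theorem. We cut a monodromy into small steps and absorb each step into Dehn twists of controlled sign. By Tsang's theorem, these twists cost only closed orbits. This produces a flexibility theorem, and local moves then correct the action of the monodromy on its prongs. The moves use Fried's sum of transverse surfaces \cite{F2}, in the spirit of Minakawa's construction \cite{DS}.

Section 2 collects what we need about flows and flat surfaces. Section 3 proves the flexibility theorem, and Section 4 constructs the local moves and proves Theorems \ref{class} and \ref{planar}. Section 5 contains an application to braids and some questions. The Appendix proves that certain fundamental groups of strata of quadratic differentials are generated by cylinder shears.

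\section{Background Information}

\subsection{Flows and Birkhoff Sections}
A pseudo-Anosov flow is smooth and uniformly hyperbolic away from finitely many singular orbits. Near these it is modelled on the suspension of a saddle with at least three prongs; see \cite[Section 2.1]{T1}. A \emph{Birkhoff section} is an immersed compact connected surface whose interior is embedded and transverse to the flow, whose boundary lies on closed orbits, and which meets every orbit segment of some fixed length.

Our \emph{pseudo-Anosov maps} are orientation preserving maps of closed connected oriented surfaces. We allow $1$-pronged singularities, and we include linear Anosov maps of the torus. The words ``type'' and ``non-orientable'' apply to a map through its suspension flow. Thus $f$ is non-orientable if its foliations are non-orientable or if it reverses their orientations. We write $f\approx f'$ if the suspensions are almost equivalent.

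Let $Z$ be a non-empty finite invariant set containing the singularities of $f$. We denote by $M_Z$ the mapping torus of $f$ on the complement of $Z$, and by $u_0\in H^1(M_Z)$ the class of the fibration. The following facts are due to Fried, Brunella and Thurston; see \cite{F1,F2,Br,Th} and \cite[Expos\'e 14]{FLP}.

\begin{lemma}\label{fried}
\begin{enumerate}
\item A transitive pseudo-Anosov flow has a Birkhoff section. The return map of any Birkhoff section is pseudo-Anosov once each boundary circle is collapsed to a point.
\item The classes in $H^1(M_Z;\R)$ which are non-negative on all closed orbits form the closed cone over a fibered face of the Thurston norm ball. This cone contains no line, and $u_0$ is in its interior. A primitive integral class in the interior is dual to a connected cross section of the flow, with pseudo-Anosov return map.
\item If a transitive pseudo-Anosov flow is almost equivalent to the suspension of a pseudo-Anosov map in genus $g$, then it has a Birkhoff section of genus $g$.
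\end{enumerate}
\end{lemma}

For (3), compare \cite[Section 2.2]{T2}. One may also remove the singular orbits and the boundary of a section given by (1). The class of the genus $g$ fibration then lies in the cone of (2). Being fibered, it lies in the interior, and so it is represented by a Birkhoff section.

The stable prongs along a periodic orbit of $f$ are permuted by $f$, and also by the counterclockwise rotation $\rho$ about each point. These permutations commute and together act transitively. Let $d$ be the number of cycles of $f$ and $a$ their common length, and define $m\in\Z/a$ by $\rho^df^m=1$. We call $(d,a,m)$ the \emph{signature} of the orbit. It determines the set of prongs with its two permutations up to isomorphism. The orbit has $d$ stable half-leaves, and consists of $\gcd(a,m)$ points with $da/\gcd(a,m)$ prongs each. A regular orbit of period $p$ has signature $(2,p,0)$ or $(1,2p,p)$, and is called \emph{untwisted} or \emph{twisted} accordingly.

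For an orbit in $Z$, the stable half-leaves meet the peripheral torus in $d$ copies of a primitive curve $\lambda$, oriented by the flow. Let $\mu$ be a curve crossing each copy once, counterclockwise. For a cross section with class $u$, the corresponding orbit of the return map has signature
\begin{equation}\label{sig}
\big(d,\ u(\lambda),\ u(\mu)\bmod u(\lambda)\big).
\end{equation}

\subsection{Flat Surfaces and Shears}
A \emph{flat surface} is a closed connected Riemann surface with a non-zero holomorphic quadratic differential $q$. Away from the zeros it has coordinates $(x,y)$, defined up to sign and translation. The horizontal prongs at a zero of order $k$ cut a neighborhood into $k+2$ half-disks, which we call \emph{sectors}.

For $k_1,\dots,k_s\geq2$ and $n\geq1$, let $\cP=\cP(k_1,\dots,k_s,1^n)$ be the space of flat surfaces with zeros of these orders and with labelled sectors. The labels are taken from a fixed set, on which the rotation $\rho$ is prescribed. The space $\cP$ is a manifold, and square-tiled surfaces are dense in it.

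Surfaces near a given one in its stratum are obtained by adding to $\sqrt q$ a small closed $1$-form which vanishes near the zeros and is anti-invariant on the orientation double cover. Hence every point has a contractible neighborhood, called a \emph{chart}, with a continuous family of maps $\psi_{Y,Y'}\colon Y\to Y'$ such that
\[
\psi_{Y',Y''}\psi_{Y,Y'}=\psi_{Y,Y''}.
\]
These maps are smooth away from the zeros. Their derivative is $\pm I$ near the zeros, and is everywhere as close to $\pm I$ as we wish.

Shearing a flat cylinder along its core until it has made one full turn defines a loop in $\cP$, called a \emph{shear loop}. The next lemma is proved in the Appendix.

\begin{lemma}\label{shears}
Fix $k_1,\dots,k_s\geq2$, where $s\geq0$. If $n$ is sufficiently large and $4$ divides $n+\sum k_i$, then $\cP(k_1,\dots,k_s,1^n)$ is non-empty and connected, and its fundamental group is normally generated by shear loops.
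\end{lemma}

We call a stratum \emph{flexible} if it satisfies this conclusion.

\section{Almost Equivalences from Dehn Twists}

\begin{theorem}\label{flex}
Let $f_1$ and $f_2$ be pseudo-Anosov maps without $1$-prongs whose singular orbits have the same list of signatures. If the corresponding stratum is flexible, then $f_1\approx f_2$.
\end{theorem}

We prepare for the proof with a definition, two lemmas and an example, which lead to the basic construction in Lemma \ref{absorb}.

\begin{definition}
A map between flat surfaces is \emph{admissible} if it is an orientation preserving homeomorphism which matches the zeros, is a diffeomorphism elsewhere, and is affine and area preserving near each zero. Let $\Theta(x,y)=xy$, a well-defined quadratic form on tangent vectors. An admissible map $F$ is \emph{monotone} if $\Theta(DF\,v)\geq\Theta(v)$ for all $v$. It is \emph{strict} if the inequality is strict for $v\neq0$. We use the same words for matrices of positive determinant.
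\end{definition}

Strictness is an open condition, and a strict matrix has positive entries up to an overall sign. A product of monotone maps with one strict factor is strict. A pseudo-Anosov map without $1$-prongs is strict for a flat structure in which its derivative is
\[
A_t=\begin{pmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t\end{pmatrix},\qquad t>0.
\]

In a horizontal cylinder, a \emph{twist} is a map $(x,y)\mapsto(x+\varphi(y),y)$. Here $\varphi$ is smooth and non-decreasing, vanishes near the bottom, and is a multiple of the circumference near the top. Twists $(x,y)\mapsto(x,y+\varphi(x))$ in vertical cylinders are defined likewise. Twists are monotone.

\begin{lemma}\label{strict}
A strict map $F\colon X\to X$ is conjugate to a pseudo-Anosov map. Its singularities are the zeros of $X$, with one stable prong in each sector. Isotopic strict maps are conjugate.
\end{lemma}

\begin{proof}
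By compactness, $\Theta(DF\,v)-\Theta(v)\geq c|v|^2$ for some $c>0$. So non-zero vectors with $\Theta\geq0$ grow exponentially in the future, and those with $\Theta\leq0$ grow exponentially in the past. By the cone criterion, $F$ is uniformly hyperbolic away from the zeros, with $\Theta>0$ on $E^u$ and $\Theta<0$ on $E^s$.

We check that $F$ is expansive. Two nearby points are joined by one straight segment, or by two segments meeting at a zero with angles at least $\pi$. In the first case suppose that $\Theta\geq0$ on the segment, the other sign being symmetric. Its forward images are transverse to the measured foliation $|dx+dy|$, and so minimize its measure relative to their endpoints. Hence their lengths are comparable to the distance between their endpoints in the universal cover. These lengths tend to infinity, by a bounded factor at each step, so the points separate to a definite distance. In the second case the images of the two segments form a geodesic as long as they stay where $F$ is affine. One of the segments grows in the future or the past, so again the points separate.

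An expansive homeomorphism of a closed oriented surface is conjugate to a pseudo-Anosov map without $1$-prongs \cite{Hi,Le}. Singularities are periodic, and the local stable sets of the periodic points of $F$ are as claimed. Finally, isotopic pseudo-Anosov maps without $1$-prongs are conjugate \cite[Expos\'e 12]{FLP}.
\end{proof}

We recall Tsang's theorem \cite[Construction 1.1 and Theorem 1.3]{T1}. Let $c$ be an embedded closed curve in a transitive pseudo-Anosov flow which avoids the singular orbits and is transverse to both weak foliations. Suppose that $c$ is \emph{steady}: whenever the forward flow carries a point of $c$ to a point of $c$, the image of $Tc$ lies strictly between $Tc$ and $E^u$, modulo the flow direction. Cut along a thin transverse annulus containing $c$, and reglue by a power of a Dehn twist which moves $E^u$ towards $Tc$ without crossing $E^s$. For a suitable representative of this power, the result is a pseudo-Anosov flow almost equivalent to the original one.

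\begin{lemma}\label{twist}
Suppose that a self-map of a flat surface is a product of monotone maps, one of which is strict. Insert between two factors a monotone self-map isotopic to a product of twists. Then the almost equivalence class does not change.
\end{lemma}

\begin{proof}
By cyclic permutation and Lemma \ref{strict}, it suffices to show that $TF\approx F$ for $F$ strict and $T$ a twist. We take $T$ horizontal, the vertical case being symmetric.

Away from the zeros, $E^s$ and $E^u$ are $C^1$ with bounded derivatives, by the usual section theorem \cite{HP}. Projecting along them onto the prongs gives a bi-Lipschitz chart at each zero, in which $F$ is still linear and the foliations are standard. So the suspension of $F$ is a pseudo-Anosov flow, of the same kind as those which Tsang's surgery produces from affine maps. It is transitive by Lemma \ref{strict}.

The core $c$ of the cylinder has $\Theta=0$, so it is transverse to $E^s$ and $E^u$. For $k\geq1$, the image of the horizontal line under $DF^k$ lies in the same pair of quadrants of $E^s\oplus E^u$ as the horizontal line, and has $\Theta>0$. It therefore lies strictly between the horizontal line and $E^u$. Thus $c$ is steady. Also, $T$ moves $E^u$ towards the horizontal inside $\{\Theta>0\}$, so it has the permitted sign. Surgery along an annulus in the fiber gives a pseudo-Anosov suspension flow with return map isotopic to $TF$. This return map is expansive, and hence conjugate to $TF$.
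\end{proof}

\begin{example}
Put $R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. These matrices are monotone, and $RL$ and $LR$ are strict. Let $Y$ be square-tiled. The affine map $Y\to R^{-1}Y$ is not monotone. For suitable $N$, however, $R^N$ is the derivative of an affine multitwist of $Y$. So the same surface $R^{-1}Y$ is reached by the monotone map $R^{N-1}$. A step with the wrong sign has been absorbed into Dehn twists with the right sign.
\end{example}

We now absorb arbitrary small steps. Call an admissible map \emph{small} if $B\cdot LR$ and $RL\cdot B$ are strict for every value $B$ of its derivative. From now on charts are chosen so that all their maps $\psi_{Y,Y'}$ are small.

\begin{lemma}\label{absorb}
Each square-tiled surface $Y$ has a strict affine self-map $E_Y$, inducing the identity on sectors, with the following properties.
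\begin{enumerate}
\item Inserting $E_Y$ in a product as in Lemma \ref{twist} does not change the almost equivalence class.
\item For every small $\psi$, the maps $\psi E_Y$ and $E_Y\psi$ are strict whenever they are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
The $SL_2(\Z)$-orbit of $Y$ is finite. Choose $N\geq2$ so that $R^N$ and $L^N$ are derivatives of affine multitwists on every surface of this orbit. Factor the multitwist $L^N$ of $Y$ as
\[
Y\to LY\to L^{N-1}Y\to Y,
\]
and insert the multitwist $R^N$ at both intermediate surfaces. Call the result $E_Y$. Three applications of Lemma \ref{twist} give (1). The derivative of $E_Y$ is $(LR)\,R^{N-1}L^{N-2}R^{N-1}\,(RL)$, which gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
Label the sectors so that $f_1$ and $f_2$ induce the same permutation $w$ of the labels. For $X\in\cP$, let $wX$ be the same surface, relabelled so that the identity map $wX\to X$ induces $w$.

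Let $X$ be square-tiled and let $\gamma$ be a path from $X$ to $wX$. Perturb $\gamma$ and subdivide it at square-tiled surfaces $Y_0,\dots,Y_k$, so that each piece lies in a chart. To the $i$th piece assign the strict map
\[
E_{Y_i}\,\psi_{Y_{i-1},Y_i}\,E_{Y_{i-1}}.
\]
The product of these maps is a strict self-map $G_\gamma$ of $X$ inducing $w$. Let $\Phi(\gamma)$ be its almost equivalence class. We establish four properties.

\emph{(a) $\Phi(\gamma)$ depends only on the homotopy class of $\gamma$.} The isotopy class of the map $\psi$ of a piece is given by parallel transport along that piece. So the choice of charts does not matter, by Lemma \ref{strict}. Two homotopic subdivided paths are related by finitely many moves which replace $(Y,Y'')$ by $(Y,Y',Y'')$ inside one chart, or the reverse. This move inserts $E_{Y'}^2$ between the strict maps $E_{Y''}\psi_{Y',Y''}$ and $\psi_{Y,Y'}E_Y$, so Lemma \ref{absorb} applies.

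\emph{(b) If $\delta$ is a path from $X$ to another square-tiled surface, then $\Phi(\delta^{-1}\cdot\gamma\cdot w\delta)=\Phi(\gamma)$.} Indeed, a cyclic permutation of the product for this path is the product for $\delta\cdot\delta^{-1}\cdot\gamma$.

\emph{(c) Inserting a conjugate of a shear loop does not change $\Phi$.} After a rotation and a perturbation, the loop shears a horizontal cylinder of a square-tiled surface $Y$. By (a), we may assume that $Y$ is a subdivision point of $\gamma$. Insert a single twist $T$ of this cylinder into $G_\gamma$. Write $T$ as a product of many monotone fractional shears, by rational fractions of a turn. The intermediate surfaces $Y'$ are square-tiled and subdivide the shear loop. Inserting the maps $E_{Y'}$ gives, up to isotopy, the product assigned to the new path. None of these insertions changes the class. The case of the inverse loop follows from (a).

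\emph{(d) The class of each $f_j$ is $\Phi(\gamma_j)$ for some path $\gamma_j$.} Let $f_j$ have derivative $A_t$ on $X_j$. The surfaces $A_\tau X_j$, $0\leq\tau\leq t$, form a path from $X_j$ to $wX_j$. A fine subdivision writes $f_j$ as a product of strict affine maps. Move the subdivision points to square-tiled surfaces, the two ends in the same way. If they move little enough, the factors, corrected by the maps $\psi$, remain strict. Their product is conjugate to $f_j$. Now insert the maps $E$ as in (c).

Since $\cP$ is connected, (b) lets us assume that $\gamma_1$ and $\gamma_2$ have the same endpoints. They then differ by a product of conjugates of shear loops and their inverses. By (a) and (c), $\Phi(\gamma_1)=\Phi(\gamma_2)$.
\end{proof}

\begin{remark}\label{anywhere}
If $\cP$ is connected, every square-tiled $X\in\cP$ has a strict self-map inducing $w$, namely $G_\gamma$. Its derivative is the same matrix near all the zeros.
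\end{remark}

\section{Birkhoff Sections of Non-orientable Flows}

\begin{theorem}\label{maps}
If two non-orientable pseudo-Anosov maps $f_1$ and $f_2$ have the same type, then $f_1\approx f_2$.
\end{theorem}

We will change both maps until Theorem \ref{flex} applies. The changes use the following form of Fried's construction.

Let $F$ be pseudo-Anosov or strict. Let $\sigma$ be a sum of oriented arcs with endpoints in $Z$, and let $P$ be a region of the surface with $\partial P=F^k\sigma-\sigma$ for some $k\geq1$. Together with the strips swept out by $\sigma$ in time $k$, the region $P$ forms a locally finite $2$-cycle in $M_Z$. Let $v_P\in H^1(M_Z;\Z)$ be the intersection number with this cycle, with $P$ cooriented by the flow. Regarding a closed orbit $\gamma$ also as a finite subset of the surface, we have
\begin{equation}\label{pos}
v_P(\gamma)\geq|\gamma\cap\operatorname{int}P|\geq0.
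\end{equation}
This is clear if $\gamma$ avoids the strips. In general, follow $\gamma$ many times along a nearby orbit which avoids them, and close up by a short arc. The error is bounded independently of the number of turns.

We first remove the $1$-prongs and normalize the orbits which make up the type.

\begin{lemma}\label{start}
Let $f$ be a non-orientable pseudo-Anosov map of type $(d_1,\dots,d_l)$. There is an integer $N_0$ such that, for every positive multiple $N$ of $N_0$, we have $f\approx f'$ for a non-orientable map $f'$ with the following singular orbits: one of signature $(d_i,N,0)$ for each $i$, and otherwise only orbits with $d=2$.
\end{lemma}

\begin{proof}
Fix a non-empty finite invariant set $Z$ containing the singularities.

Consider a small rectangle disjoint from $Z$, with sides along the foliations and with periodic points $p,p'$ at two opposite corners. Choose unstable and stable coordinates with $p=(0,0)$ and $p'=(1,1)$. Let $k$ be a large multiple of twice both periods, and let $\Lambda$ be the stretch factor of $f^k$. The affine branches of $f^k$ at $p$ and $p'$ show that $f^k$ exchanges the points
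\[
c=\tfrac1{\Lambda+1}(1,\Lambda),\qquad c'=\tfrac1{\Lambda+1}(\Lambda,1).
\]
It maps $[p,c]$ to $[p,c']$ and $[p',c']$ to $[p',c]$. So the parallelogram $P$ with vertices $p,c',p',c$ has boundary $f^k\sigma-\sigma$, where $\sigma=\pm([p,c]+[p',c'])$. This is Fried's pair of pants. The class $v_P$ is defined once the orbits of $p$, $p'$ and $c$ are removed, and it vanishes on the peripheral tori of $Z$.

The period of $c$ divides $2k$ but not $k$, so $2k$ is an odd multiple of it. As $Df^{2k}$ has positive eigenvalues at $c$, this point is untwisted. Thus untwisted periodic points are dense. This has two consequences.

First, every point outside $Z$ is interior to such a parallelogram with all vertices untwisted.

Second, the untwisted orbits span $H_1(M_Z;\mathbb{Q})$. All closed orbits together span it, since the cone in Lemma \ref{fried}(2) contains no line. Given any periodic $p$, take $p'$ untwisted. The boundary of the pair of pants then expresses the orbit of $p$ in terms of untwisted ones.

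On each peripheral torus of $Z$, prescribe the values $(1,0)$ on $(\lambda,\mu)$ if $d\geq2$, and the values $(2,1)$ if $d=1$. The $1$-cycle on these tori dual to the prescribed values is rationally homologous in $M_Z$ to a combination of untwisted orbits. After removing those orbits, duality gives a rational class $v$ with the prescribed values.

Let $U$ be a small neighborhood of $Z$. There are $\epsilon>0$ and an integer $C$ such that every remaining closed orbit satisfies
\[
v(\gamma)\geq\epsilon|\gamma|-C|\gamma\setminus U|.
\]
To see this, represent $v$ by a cocycle on the compact manifold obtained by blowing up the removed orbits. Each step of $\gamma$ contributes a bounded amount. A piece of $\gamma$ which stays in $U$ runs parallel to a curve $\lambda$, and $v(\lambda)>0$. So it contributes a positive multiple of its length, up to a bounded error. There are at most $|\gamma\setminus U|$ maximal such pieces.

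Cover the complement of $U$ by the interiors of finitely many parallelograms with untwisted vertices. Remove the orbits of the vertices, and let $v'$ be the sum of the classes $v_P$. By \eqref{pos}, the class $u_1=v+Cv'$ satisfies $u_1(\gamma)\geq\epsilon u_0(\gamma)$, so it is interior to the fibered cone.

Choose $N_1$ with $N_1u_1$ integral, and put $N_0=N_1^2$. Let $v''$ be the primitive integral class which is a positive multiple of $v'$. Then $u=Nu_1+v''$ is also interior to the cone. It is primitive. Indeed, a prime dividing $u$ divides its peripheral value $N$, hence divides $N/N_1$ and the class $Nu_1$, and hence would divide $v''$.

Let $f'$ be the return map for $u$. By \eqref{sig}, the orbits in $Z$ now have signature $(d,N,0)$ if $d\geq2$, and the regular signature $(1,2N,N)$ if $d=1$. All other removed orbits have $d=2$. Removing finitely many orbits does not affect orientability.
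\end{proof}

The next two moves take place in an annulus. Let $G$ be a strict map, and let $A=\R/\ell\Z\times[0,\eta]$ be a horizontal annulus. Suppose that $I=\{x=\xi(y)\}$ is an arc across $A$ such that $G(I)\subset A$ and $G$ preserves $y$ along $I$. For a twist $T$ in $A$, the strict map $F=TG$ satisfies
\[
F(\xi(y),y)=(\xi(y)+D(y),y)
\]
for a real function $D$. Strictness, applied to the vector $(\xi',1)$, gives $D'>0$. By the choice of $T$ we can make $D(\eta)$ as large as we wish. We use $t=x-\xi(y)$ and $D$ as coordinates on $A$, so that
\[
I=\{t=0\},\qquad F(I)=\{t=D\}.
\]

The interior points of $I$ with $D\in\ell\Z$ are fixed by $F$. At such a point, the upward halves of $I$ and $F(I)$ bound the \emph{upper wedge}, and the downward halves bound the \emph{lower wedge}. Both wedges have angle less than $\pi$. If the point is untwisted, $DF$ preserves each quadrant of $E^s\oplus E^u$, so neither wedge contains a stable prong. If it is twisted, $DF$ exchanges opposite quadrants, so each wedge contains exactly one stable prong.

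By a \emph{quadruple} we mean two orbits of signature $(1,3,1)$ together with two of signature $(1,3,-1)$. It consists of four simple zeros.

\begin{lemma}\label{add}
Let $f$ be a non-orientable pseudo-Anosov map without $1$-prongs.
\begin{enumerate}
\item There is $f'\approx f$ whose singular signatures are those of $f$ together with a quadruple.
\item If $f$ has a simple zero, there is $f'\approx f$ whose singular signatures are those of $f$ together with two copies of $(2,2,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugating by a map $\psi$ close to the identity, we regard $f$ as a strict map of a square-tiled surface. Choose $p$ such that $p$ and $f(p)$ are interior to squares. Join $f(p)$ to $p$ by horizontal and vertical segments, each on a closed leaf inside a cylinder. For each segment there is a twist whose function $\varphi$ is constant near that leaf and which moves the start of the segment to its end. Composing $f$ with these twists gives a strict map $G\approx f$ which fixes $p$.

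If the flat surface has non-trivial holonomy, we can make $p$ twisted or untwisted by our choice of path. This is the case in (2). Otherwise $f$ reverses the orientations of its foliations, and $p$ is twisted. We take $p$ twisted for (1) and untwisted for (2).

The entries of $DG$ are non-zero. So near $p$ the equation $y\circ G=y$ defines an arc $I$ which is a graph over $y$. Take a thin annulus $A$ above the closed leaf through $p$, and rescale so that $\ell=1$. Choose $F=TG$ with $D(0)=0$ and $D(\eta)>4$. By Lemma \ref{twist}, $F\approx f$, and the two maps have the same singular signatures.

Let $p_j\in I$ be the fixed point with $D=j$, for $1\leq j\leq4$. It is twisted exactly when $p$ is. Let $\sigma$ consist of the arcs of $I$ from $p_1$ to $p_2$ and from $p_4$ to $p_3$. Put
\begin{multline*}
P=\{1\leq D\leq2,\ 0\leq t\leq D-1\}\ \cup\ \{2\leq D\leq3\}\\
\cup\ \{3\leq D\leq4,\ D-3\leq t\leq1\}.
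\end{multline*}
Then $\partial P=F\sigma-\sigma$. Let $Z$ consist of the zeros and the points $p_j$, and put $u=u_0+v_P$. By \eqref{pos}, $u$ is interior to the fibered cone. Up to a common sign, its values on small circles about $p_1,\dots,p_4$ are the coefficients $-1,1,1,-1$ of $\partial\sigma$. In particular $u$ is primitive. Let $f'$ be its return map. The signatures at the old zeros are unchanged.

Near $p_1$ the region $P$ is the upper wedge, and near $p_4$ it is the lower wedge. Near $p_2$ it is the complement of the lower wedge, and near $p_3$ the complement of the upper wedge. The number $v_P(\lambda)$ counts the stable prongs in one $F$-cycle which point into $P$.

In the untwisted case, $u(\lambda)$ therefore takes the values $1,2,2,1$, and we may take the small circle as $\mu$. So $p_1$ and $p_4$ remain regular, while $p_2$ and $p_3$ acquire signature $(2,2,1)$.

In the twisted case, $u(\lambda)=2+1=3$ at all four points. The small circle equals $2\mu$ modulo $\lambda$. So $m=\pm1$ modulo $3$, and each sign occurs twice.
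\end{proof}

\begin{lemma}\label{turn}
There is a sign $\varepsilon=\pm1$ with the following property. Let $f$ be a non-orientable pseudo-Anosov map without $1$-prongs which has a singular orbit of signature $(2,a,m)$. Then there is $f'\approx f$ for which this signature is replaced by $(2,a,m+\varepsilon)$. The other singular signatures of $f'$ are those of $f$, together with $a-1$ copies of $(2,2,1)$ and some quadruples.
\end{lemma}

\begin{proof}
Add many quadruples by Lemma \ref{add}, so that the stratum is flexible. The sectors along the given orbit form two $f$-cycles, which alternate around each zero. Let $U_j=f^j(U_0)$, $j\in\Z/a$, be one of these cycles.

We first choose a convenient surface in $\cP$. View each $U_j$ as an upper half-disk. Join the right prong of $U_{j+1}$ to the left prong of $U_j$ by a horizontal edge of length $1$. Every prong of the orbit is used once. We obtain a connected ribbon graph, one of whose faces passes through exactly the sectors $U_j$. Attach a horizontal cylinder to each face.

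Close all but one of these cylinders with a \emph{cap}. A cap is a horizontal cylinder whose far end is divided into six equal edges, with opposite edges glued by maps $z\mapsto -z+c$. It has genus one and contains two simple zeros. Glue the last cylinder into a horizontal slit in a closed flat surface $Y$, suitably scaled. The ends of the slit become simple zeros.

The caps and the slit use at most $2a+2$ simple zeros, and $Y$ must carry all remaining zeros. Their total order is divisible by $4$, by Gauss--Bonnet. So $Y$ exists by Lemma \ref{shears}, provided we added enough quadruples. We choose all pieces square-tiled, and call the result $X$.

By Remark \ref{anywhere}, $X$ has a strict map $G$ which permutes the sectors as $f$ does. Let $A=\R/a\Z\times[0,\eta]$ be a thin annulus along the distinguished face, with $U_j$ centered at $(-j,0)$. In coordinates centered at $U_j$ and $U_{j+1}$, the map $G$ is given by a positive matrix independent of $j$. There is a unique $\xi$ for which this matrix sends $(\xi,1)$ to a vector with second coordinate $1$.

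The arcs $I_j=\{x=-j+\xi y\}$ are thus of the kind considered above. They share the same function $D$, with $D(0)=-1$. Choose $F=TG$ with $D(\eta)>a$. By Theorem \ref{flex}, $F\approx f$.

Put $t=x-\xi y$. Let $p_j\in I_j$ be the point with $D=0$, and let $p'\in I_0$ be the point with $D=a$. These are untwisted fixed points. Let $\sigma$ consist of the arcs of the $I_j$ from the bottom of $A$ to $p_j$, and the arc of $I_0$ from $p'$ to $p_0$. Put
\[
P=\bigcup_{j}\{-1\leq D\leq0,\ -j-1\leq t\leq-j+D\}\ \cup\ \{0\leq D\leq t\leq a\}.
\]
Then $\partial P=F\sigma-\sigma$. As before, $u=u_0+v_P$ is interior to the fibered cone. It is primitive, since it is $\pm1$ on a circle about $p'$. We compute the signatures of its return map from \eqref{sig}.

Near $p'$, the region $P$ is the lower wedge, so $u(\lambda)=1$ and the orbit is regular. Near $p_0$, it is the complement of both wedges. So $u(\lambda)=2$ and $u(\mu)=\pm2$, and this orbit is regular too. Near $p_j$ with $j\neq0$, it is the complement of the lower wedge, and the signature is $(2,2,1)$.

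At the given singular orbit, $P$ consists of the wedges between $I_{j+1}$ and $F(I_j)$. Each lies between a vector and its image under a positive matrix, and so contains no stable prong. Hence $v_P(\lambda)=0$. The strips over $\sigma$ meet the peripheral torus in a single closed curve parallel to $\lambda$, so $v_P(\mu)=\pm1$. The arcs always point away from the orbit, so this sign depends only on our orientation conventions. Finally, $P$ and $\sigma$ stay away from all other zeros.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maps}]
Apply Lemma \ref{start} to $f_1$ and $f_2$ with the same $N$. The resulting maps have no $1$-prongs. Add a quadruple to each. From now on all maps have simple zeros, and so are non-orientable.

Apply Lemma \ref{turn} repeatedly to each singular orbit of signature $(2,a,m)$ with $a\geq3$, until $m=0$ and the orbit is regular. No new singular orbit with $d=2$ and $a\geq3$ is created, so the process ends.

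The singular orbits of the $j$th map are now the orbits $(d_i,N,0)$, some number $h_j$ of orbits $(2,2,1)$, and some number $b_j$ of quadruples. The total order of its zeros is
\[
N\sum_i(d_i-2)+2h_j+4b_j,
\]
and this is divisible by $4$. Hence $h_1\equiv h_2\pmod2$. By Lemma \ref{add}(2), we can arrange that $h_1=h_2$. By Lemma \ref{add}(1), we can then make $b_1=b_2$, and so large that the stratum is flexible. Theorem \ref{flex} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The number $d(\gamma)$ is the number of path components of the set of points outside $\gamma$ whose forward orbits converge to $\gamma$. This description still makes sense when $\gamma$ is removed and becomes an end. So almost equivalence preserves the type. The converse follows from Lemma \ref{fried}(1) and Theorem \ref{maps}. An Anosov flow has empty type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{planar}]
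By Poincar\'e--Hopf, a pseudo-Anosov map of the sphere has a $1$-prong. So a flow with a planar Birkhoff section is non-orientable.

Conversely, let the flow be non-orientable, of type $(d_1,\dots,d_l)$. By Theorem \ref{maps} and Lemma \ref{fried}, it suffices to find a non-orientable pseudo-Anosov map of this type in each genus.

Take a quadratic differential on the sphere with zeros of orders $d_i-2$ and with $4+\sum(d_i-2)$ simple poles. Perturb it in its stratum to be square-tiled. A product of affine multitwists with derivative $R^NL^N$ is a pseudo-Anosov map $f$ fixing all prongs at the singularities. It is non-orientable and has the required type.

For $g\geq1$, choose $2g+2$ periodic points of $f$, of which one is a pole and the others are regular. The double cover branched at these points has genus $g$. Some power of $f$ has a lift which fixes all prongs over the singularities and the branch points. Compose this lift with the deck involution. Each zero then gives one orbit of period two with $d=d_i$, and all other orbits have $d\leq2$. The point over the chosen pole is regular and twisted, so the map is non-orientable.
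\end{proof}

\section{Final Remarks and Questions}

\begin{example}
The unit tangent bundle of a closed non-orientable hyperbolic surface is an orientable $3$-manifold. The geodesic flow on it is non-orientable, since a one-sided closed geodesic is a twisted orbit. So this flow has a planar Birkhoff section. It is almost equivalent to the suspension of every matrix in $SL_2(\Z)$ of trace less than $-2$.
\end{example}

For surface maps, comparison with the spherical model gives the following statement. Both fibrations in it are cross sections of one flow, and so belong to one fibered cone.

\begin{theorem}
Every non-orientable pseudo-Anosov map has a finite invariant set $Z$ such that its fibered cone in $H^1(M_Z)$ contains a fibration with planar fiber.
\end{theorem}

Onaran's planar open books can be chosen to contain any given link \cite{On}. Our argument does not keep track of individual regular orbits, and it does not control boundary multiplicities.

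\begin{question}
Is every finite set of closed orbits of a non-orientable transitive pseudo-Anosov flow contained in the boundary of a planar Birkhoff section?
\end{question}

\begin{question}
Which of these flows have an embedded planar Birkhoff section?
\end{question}

Both Tsang's theorem and the Appendix use the orientation of the ambient manifold.

\begin{question}
What are the almost equivalence classes of transitive Anosov flows on non-orientable $3$-manifolds?
\end{question}

\section{Appendix}

Here we prove Lemma \ref{shears}. For abelian differentials, strata with labelled prongs were studied by Boissy \cite{Bo}, and the subgroup generated by shears by Calderon and Salter \cite{CS}. Viewing a stratum with many simple zeros as a family of discriminant complements follows \cite{DL,Sa}.

Define $g$ by $4g-4=n+\sum k_i$. Let $V\to\mathcal M_{g,s}$ be the vector bundle whose fiber over $(C,x_1,\dots,x_s)$ is the space of sections of
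\[
\cL=K_C^2\big(-\textstyle\sum k_ix_i\big).
\]
Fundamental groups and Picard groups are those of stacks. Equivalently, one may discard the curves with automorphisms, which have codimension at least two.

We call the zeros of a section of $\cL$ its \emph{free zeros}. Let $D_0\subset V$ be the locus where two free zeros coincide, and let $D_i$ be the locus where a free zero equals $x_i$. Put $\cH=V\setminus\bigcup_{i\geq0}D_i$.

We take $g$ large. By Riemann--Roch, any bounded number of jet conditions on sections of $\cL$ are then independent. In particular $\cH$ is non-empty, the $D_i$ are irreducible divisors, and the loci of prescribed collisions used below are non-empty and connected.

We have $\cH=\cP/W$, where
\[
W=W_0\times\prod_i\Z/(k_i+2),\qquad W_0=\Z/3\wr S_n.
\]
Let $Q$ be the quotient of $\pi_1(\cH)$ by the normal subgroup generated by shear loops. Transport of sectors defines a homomorphism $\nu\colon Q\to W$, with kernel $K$. We must show that $\nu$ is an isomorphism.

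\medskip\noindent\textbf{Step 1: Generators.}
Some surface in $\cH$ has a cylinder with non-separating core. To get one, glue a flat torus along a slit to a surface of the analogous stratum in genus $g-1$, and perturb in $V$.

A non-separating Dehn twist normally generates the pure mapping class group $\pi_1(V)$. Hence $Q$ is normally generated by a meridian $h$ of $D_0$ and meridians $t_i$ of the $D_i$, $i\geq1$.

\medskip\noindent\textbf{Step 2: Local braid groups.}
A \emph{cluster of size $r$} is a point $p$ where a section of $\cL$ vanishes to order $r$, with $r\geq2$ or $p=x_i$. Its \emph{local group} $B$ is the braid group of $r$ points in a small disk about $p$, punctured at $x_i$ if $p=x_i$.

Near a section with clusters of bounded total size, the map recording the free zero divisor in these disks is a submersion. So the local fundamental group of $\cH$ is the product of the local groups.

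Let $\Sigma$ be the connected locus of sections with exactly one cluster, of a given size, lying at a given $x_i$ or at an unmarked point. A path in $\cH$ running close to $\Sigma$ transports the local group according to the motion of the points in the disk. Thus $B\to Q$ is well defined up to conjugation. A loop close to $\Sigma$ acts on the image of $B$ as conjugation by an element of $B$.

Suppose that two zeros of orders $k$ and $k'$ make one full turn about each other. The leading coefficient of $q$ at the first zero winds $k'$ times, so its sectors are shifted by $-k'$ places. Thus $\nu(h)$ exchanges two simple zeros, and $\nu(h^2)$ shifts the sectors of both by $-1$. Also, $\nu(t_i)$ shifts the sectors at $x_i$ by $-1$ and fixes those at the other $x_j$.

The vectors $(1,1,0)$, $(1,0,1)$ and $(0,1,1)$ generate $(\Z/3)^3$. Therefore:
\begin{itemize}
\item[$(*)$] For a cluster of size $3$, the group $\nu(B)$ consists of all elements of $W$ supported on the zeros in its disk.
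\end{itemize}
The space of sections with an ordered pair of free zeros is connected. So the image of $Q$ in $S_n$ is $2$-transitive. It contains a transposition, and hence is $S_n$. With $(*)$, this shows that $\nu$ is onto. In particular $\cP$ is connected.

\medskip\noindent\textbf{Step 3: We have $K=[Q,K]$.}
We use the exact sequence
\[
H_2(Q)\to H_2(W)\to K/[Q,K]\to H_1(Q)\to H_1(W)\to0.
\]

The group $H_1(W_0)=\Z/6$ is generated by $\nu(h)$. We have $H_2(W_0)\cong H_2(S_n)=\Z/2$ by \cite{DM}, and $H_2(S_n)$ is generated by the torus of two disjoint transpositions.

Consider a section with two unmarked clusters of size $2$ and a cluster of size $1$ at every $x_i$. It gives pairwise commuting meridians $h,h',t_1,\dots,t_s$. The torus of $(h,h')$ generates $H_2(W_0)$. Modulo this summand, the tori of $(h,t_i)$ generate the K\"unneth summands $H_1(W_0)\otimes\Z/(k_i+2)$. Modulo all of these, the tori of $(t_i,t_j)$ generate the remaining summands. So $H_2(Q)\to H_2(W)$ is onto.

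It remains to show that
\begin{equation}\label{bound}
|H_1(Q)|\leq6\prod(k_i+2)=|H_1(W)|.
\end{equation}
Extend $V$ to a vector bundle $\overline V$ over the stack of irreducible stable pointed curves. By \cite{AC}, $\operatorname{Pic}(\overline V)$ is freely generated by the Hodge class $\lambda_1$, the boundary class $\delta$ and the cotangent classes $\Psi_i$.

Let $\omega$ be the relative dualizing class of the universal curve $\pi$, and let $\zeta=2\omega-\sum k_ix_i$. Outside codimension two, the free zeros form a finite cover of $\overline V$, simply branched over $\overline D_0$. By adjunction, $[\overline D_0]=\pi_*(\zeta(\zeta+\omega))$. The divisor $\overline D_i$ is the zero locus of evaluation at $x_i$. With Mumford's formula $\pi_*\omega^2=12\lambda_1-\delta$, we get
\[
[\overline D_0]=72\lambda_1-6\delta+\sum c_i\Psi_i,\qquad[\overline D_i]=(k_i+2)\Psi_i
\]
for some integers $c_i$. For $s=0$, compare \cite{KZ}.

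Stretching a non-separating cylinder to infinite length, with all possible twists, gives a plumbing disk in $\overline V$. This disk misses the $\overline D_i$, meets the irreducible boundary divisor once transversely, and is bounded by a shear loop. So a homomorphism $\chi\colon Q\to\Z/e$ defines a cyclic cover of $\overline V$ branched only along the $\overline D_i$. Hence the class
\[
\chi(h)[\overline D_0]+\sum\chi(t_i)[\overline D_i]
\]
is divisible by $e$. This gives $6\chi(h)=0$ and $(k_i+2)\chi(t_i)=-c_i\chi(h)$.

By Step 1, these values determine $\chi$. So for every $e$ there are at most $6\prod(k_i+2)$ such homomorphisms. Since $H_1(Q)$ is finitely generated, \eqref{bound} follows.

\medskip\noindent\textbf{Step 4: A local commutation relation.}
Let $B$ be the local group of a cluster of size $r\leq4$. Let $B^+$ be the local group for the same kind of cluster with one more free zero $z$. We regard $B$ as the subgroup supported in a smaller disk $\Delta$ which does not contain $z$. We claim:
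\begin{itemize}
\item[$(**)$] If $\kappa\in B$ and $\nu(\kappa)=1$, then $\kappa$ commutes with $B^+$ in $Q$.
\end{itemize}

Consider arcs from $z$ to a zero $y$ in $\Delta$ which cross $\partial\Delta$ once. To such an arc associate its half twist if $y$ is free, and its full twist if $y=x_i$. These elements generate $B^+$. The group $B$ acts transitively on the arcs of each of the two kinds, and it normalizes the kernel of $\nu$ on $B$. So it suffices to treat one arc of each kind. By Step 2, we may work near any convenient section.

Let $V'$ and $\cH'$ be the spaces analogous to $V$ and $\cH$ in genus $g-1$. Take $X\in V'$ and an embedded oriented horizontal segment $J$ which contains no zero, except possibly at its initial point. Cut $X$ along $J$, and glue in a suitably scaled cap as in Lemma \ref{turn}, with a fixed base point placed at the initial point of $J$. This defines $\iota(X,J)\in V$, depending continuously on $(X,J)$. The order of $q$ increases by one at each end of $J$.

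Let $\mathcal X$ be the space of pairs with $X\in\cH'$ and $J$ disjoint from the zeros, so that $\iota(\mathcal X)\subset\cH$. By shrinking $J$, we see that $\mathcal X$ is weakly equivalent to a bundle over $\cH'$. Its fiber $\widehat X$ is the orientation double cover of the complement of the zeros of $X$.

\emph{The map $\pi_1(\widehat X)\to Q$ is trivial.} Pushing a short $J$ once around a cylinder is a product of two opposite shear loops, one on each side of $J$. So the kernel contains the lifts of all cylinder curves, and by transport it contains those of all deformations of $X$.

By \cite{Zo}, we may take $X$ to consist of a single horizontal cylinder. Then $\widehat X$ has two horizontal cylinders. Modulo their cores, $\pi_1(\widehat X)$ is the fundamental group of the dual graph, whose edges we direct upwards. This graph has two vertices, with edges between them in both directions. So its fundamental group is normally generated by the directed cycles of length one and two.

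A cycle of length one comes from a saddle connection which appears on both the top and the bottom of the cylinder of $X$. The parallelogram between the two copies is a cylinder realizing it.

A cycle of length two comes from a saddle connection appearing twice on the top and another appearing twice on the bottom, with one copy of each selected. Deform $X$ so that all other horizontal saddle connections are very short and the selected copies lie one above the other. Each of the four copies now occupies nearly half of the circumference, so the other two copies are nearly aligned as well. There is then a nearly vertical closed geodesic crossing both saddle connections once, and a lift of it realizes the cycle. This proves the assertion.

Consequently, two lifts to $\mathcal X$ of a loop in $\cH'$, with the same base point, have the same image in $Q$.

Now take $X_0\in V'$ with a cluster of size $r$. Represent $\kappa$ by a very small loop $X_\tau$ in $\cH'$ near $X_0$, based at a surface $X$ without horizontal saddle connections. A horizontal ray from $y$ leaves a small convex disk $\Delta$ containing the zeros of the cluster. Place $J$ along this ray, with a definite length and with its initial point $z$ just outside $\Delta$. Then $\iota(X,J)$ is close to a section with a cluster of size $r+1$.

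For the first lift of the loop, keep $J$ nearly fixed outside $\Delta$. The image of this lift is $\kappa\in B\subset B^+$.

For the second lift, slide $J$ along the ray until $z$ is very close to $y$, and then make $J$ very short. Carry $J$ around the loop $X_\tau$, keeping it on the same prong of $y$. It returns to its position because $\nu(\kappa)=1$. Then undo the shortening and the sliding. While $J$ is being carried, the image in $\cH$ runs close to the smooth part of the divisor where $z=y$. So the image of this lift commutes with the meridian of that divisor. That meridian is the element of $B^+$ associated with the arc from $z$ to $y$ along the ray.

The two lifts agree in $Q$, which proves $(**)$.

\medskip\noindent\textbf{Step 5: Generators for a stabilizer.}
Take a base point near a section with one cluster of size $r\in\{3,4\}$. Let $S$ be the corresponding set of $r$ free zeros, and let $Q_S\subset Q$ be its stabilizer. We claim that $Q_S$ is generated by elements of two kinds:
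\begin{enumerate}
\item[(i)] elements which act on the image of $B$ as conjugation by an element of $B$;
\item[(ii)] elements which preserve $S$ and lie in the image of a local group $B^+\supset B$, joined to the base point by a path close to $\Sigma$.
\end{enumerate}

Let $\cH_r$ be the cover of $\cH$ on which a set of $r$ free zeros is chosen. Then $Q_S$ is the image of $\pi_1(\cH_r)$. This cover maps smoothly onto the moduli space $\mathcal B$ of tuples $(C,x_1,\dots,x_s,S)$, and the fibers are non-empty Zariski open subsets of vector spaces. By \cite[Lemma 1.5]{No}, for a general fiber $\mathcal F$ the sequence
\[
\pi_1(\mathcal F)\to\pi_1(\cH_r)\to\pi_1(\mathcal B)\to1
\]
is exact. As in Step 1, the shear loops account for the pure mapping class group in $\pi_1(\mathcal B)$. The group $B$ accounts for all permutations of $S$. So $Q_S$ is generated by the images of $B$ and $\pi_1(\mathcal F)$.

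Choose a general affine line $\ell_0$ in $H^0(C,\cL(-rp))$, where $p$ is the cluster point. Its direction, and all but finitely many of its points, belong to $\Sigma$. At an exceptional point, either the cluster at $p$ has size $r+1$, or one further collision occurs away from $p$. Surround the exceptional points by small disjoint disks.

Take the general fiber $\mathcal F$ over a point of $\mathcal B$ very close to $(C,x_1,\dots,x_s,rp)$. In its vector space, take a general line $\ell$ close to $\ell_0$. By Zariski's theorem, $\pi_1(\ell\cap\mathcal F)$ surjects onto $\pi_1(\mathcal F)$. All points of $\ell\setminus\mathcal F$ lie in the chosen disks. So $\pi_1(\mathcal F)$ is generated by loops inside these disks, joined to the base point by paths outside them. These paths run close to $\Sigma$.

If the cluster at $p$ grows at the center of a disk, the loops in that disk are of kind (ii). Otherwise they lie in the product of $B$ with the local group of the other collision, and are of kind (i). This proves the claim.

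\medskip\noindent\textbf{Step 6: Conclusion.}
First take $r=4$, and let $\kappa\in B$ satisfy $\nu(\kappa)=1$. By $(**)$, $\kappa$ commutes with the generators of both kinds, and so with $Q_S$. It also commutes with a half twist exchanging a point of $S$ with a point outside $S$. This half twist and $Q_S$ generate $Q$, since $Q_S$ contains the kernel of $Q\to S_n$. Hence all such $\kappa$, for all kinds of clusters of size $4$, generate a central subgroup $K_0\subset K$ of $Q$.

Next take $r=3$ and work in $Q/K_0$. There $\nu$ is injective on the image of every $B^+$, and so on the image $\overline B$ of $B$. By $(*)$, an element of $W$ preserving $S$ normalizes $\nu(B)$. So the generators of kind (ii) normalize $\overline B$, as do those of kind (i). Since $K\subset Q_S$, we obtain
\[
[K/K_0,\overline B]\subset(K/K_0)\cap\overline B=1.
\]
The local groups of size $3$ contain conjugates of $h$ and of all the $t_i$, and $K$ is normal. By Step 1, $K/K_0$ is therefore central in $Q/K_0$.

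Thus $[Q,K]\subset K_0$ and $[Q,[Q,K]]=1$. By Step 3, $K=[Q,K]=[Q,[Q,K]]=1$. This proves Lemma \ref{shears}.\hfill$\Box$

\end{document}
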